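\documentclass[a4paper]{amsart}
\usepackage{mathrsfs,amssymb}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{THEOREM}{Theorem}
\renewcommand{\theTHEOREM}{\Alph{THEOREM}}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sVec}{\mathrm{sVec}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\cba}[1]{\mathscr B_{m,#1}(\boldsymbol{\delta})}

\title[Brauer algebras and factorial growth]
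{On Brauer algebras and semisimple tensor categories of factorial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\baselineskip15pt

\begin{abstract}
In this paper, we determine the semisimple symmetric tensor categories in
characteristic zero which are generated by an object $X$ with
$\dim\End(X^{\otimes n})=O((n!)^{2-\varepsilon})$. Up to the action of a
reductive supergroup, they are products of Brauer and walled Brauer
categories. The exponent $2$ is best possible. This extends Deligne's
theorem beyond exponential growth in the semisimple case, and it
characterizes the semisimple cyclotomic Brauer algebras. The main step is a
freeness theorem for invariants which holds without any growth condition.
\end{abstract}

\sloppy\maketitle

\section{Introduction}

Brauer \cite{B} introduced the algebras $\mathscr B_n(\delta)$ in order to
decompose tensor powers for orthogonal and symplectic groups. Their
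cyclotomic analogues $\cba{n}$, of dimension $m^n(2n-1)!!$, are due to
H\"aring-Oldenburg \cite{O}. The parameters for which these algebras are
semisimple were found by Wenzl \cite{W} and Rui \cite{R} for $m=1$, and by
Rui and Xu \cite{RX} for $m\ge2$. See \cite{GW} for a recent treatment of
such criteria. When they are semisimple for all $n$, these algebras are the
centralizer algebras $\End(X^{\otimes n})$ of an object $X$ in a semisimple
symmetric tensor category \cite{D2}.

The purpose of this paper is to solve the converse problem. We ask which
semisimple towers $\End(X^{\otimes n})$ of about this size exist, and we
assume nothing about generators, relations or branching rules. It turns out
that, beyond the towers coming from supergroups, every tower which grows
substantially more slowly than the partition algebras is made of Brauer
diagrams.

Throughout, $F$ is an algebraically closed field of characteristic $0$. A
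\textsf{tensor category} is an essentially small $F$-linear abelian rigid
symmetric monoidal category with $\End(\one)=F$, whose objects have finite
length. An object is \textsf{Schur-finite} if some Schur functor kills it.
In a semisimple tensor category, $Z_\fin$ denotes the sum of the
Schur-finite simple subobjects of $Z$.

Let $\C$ be a semisimple tensor category generated by one object. By
Deligne's theorem \cite{D1}, its Schur-finite objects are representations
of a linearly reductive supergroup $G$. Let $\tC$ be the
de-equivariantization of $\C\boxtimes\sVec$ by $G$ (see
Definition~\ref{deeq}). It comes with a tensor functor
$Z\mapsto\widetilde Z$, and $\C$ is recovered from it by taking
$G$-invariant morphisms. If $\one$ is the only Schur-finite simple object
of $\C$, then $\tC=\C\boxtimes\sVec$. We write $\Rep O_\delta$ and
$\Rep GL_\delta$ for the Brauer and walled Brauer categories, completed
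under direct sums and summands. Let $b_n$ be the number of partitions of a
set with $n$ elements. Our main result is as follows.

\begin{THEOREM}\label{A}
Let $\C$ be a semisimple tensor category generated by $X\neq0$, and put
$d_n=\dim\End(X^{\otimes n})$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] $X$ is Schur-finite, and $d_n\le c^n$ for some $c$.
\item[(b)] $(d_n/n!)^{1/n}$ converges to a positive integer, and
$$
\tC\simeq\sVec\boxtimes\Rep O_{\gamma_1}\boxtimes\cdots\boxtimes
\Rep O_{\gamma_a}\boxtimes\Rep GL_{\gamma_{a+1}}\boxtimes\cdots\boxtimes
\Rep GL_{\gamma_s}
$$
for some $0\le a\le s$, $s\ge1$ and $\gamma_i\in F\setminus\mathbb Z$. Up to
parity, each simple summand of $\widetilde X$ is the unit, the generating
object of a factor, or the dual of such a generating object.
\item[(c)] For each $\varepsilon>0$, we have $d_n\ge(n!)^{2-\varepsilon}$
for all large $n$. Moreover, $\limsup_n\,(d_n/b_{2n})^{1/n}\ge1/4$.
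\end{itemize}
\end{THEOREM}

The partition algebras have dimension $b_{2n}\le(2n)!$, and they are the
centralizer algebras of the category $\Rep S_t$, which is semisimple for
$t\notin\mathbb Z_{\ge0}$ \cite{D2}. So the exponent $2$ in (c) is best
possible, and the second bound is sharp up to the constant $1/4$.
Corollary~\ref{cyc} deduces from Theorem~\ref{A} an intrinsic
characterization of the towers $\cba{n}$ which are semisimple for all $n$.

Case (a), together with the bound $d_n\ge n!$ in all other cases, is due to
Deligne \cite{D1}. Many categories of faster growth have been constructed
since then \cite{D2,K,HS1,S2}. The known recognition theorems for them
assume further structure. Tuba and Wenzl \cite{TW} prescribe the fusion
rules, and Harman and Snowden \cite{HS2} assume that the category is
generated by \'etale algebras. As far as we know, Theorem~\ref{A} is the
first classification which follows from a superexponential growth bound
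alone. It rests on the following result, in which there is no growth
hypothesis.

\begin{THEOREM}\label{B}
Let $Y$ be any object of a semisimple tensor category. There are graded
subobjects $P$ and $H$ of $\Sym Y$ such that multiplication gives
isomorphisms
$$
\Sym P\cong(\Sym Y)_\fin,\qquad \Sym P\otimes H\cong\Sym Y.
$$
In particular, if $\one$ is the only Schur-finite simple object, then the
ring of invariants $\Hom(\one,\Sym Y)$ is a polynomial ring for every $Y$.
\end{THEOREM}

Thus the linear independence of Brauer diagrams, or of partition diagrams,
is an instance of a general fact. Products of invariants satisfy no
relations, except for those caused by Schur-finite objects.

We explain the idea of the proofs. Using a variant of an argument of
Deligne \cite[\S2]{D1}, we construct a commutative algebra $O$ over which
every object has enough vectors. As in Snowden's work on twisted
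commutative algebras \cite{S1}, both even and odd vectors are needed. A
criterion of Erman, Sam and Snowden \cite{ESS} then shows that the
invariants of $\Sym Y\otimes O$ form a polynomial ring. This is a form of
the principle that polynomials of high strength behave like independent
variables \cite{AH,BDE}. The key step is to get rid of $O$. If a generating
invariant became decomposable over $O$, we show that its Jacobian ideal
would produce a Schur-finite object where there is none.

Theorem~\ref{B} says that the cumulants of the sequence which counts
invariants in tensor powers are the numbers of generating invariants. By
semisimplicity, this sequence consists of the moments of a probability
measure. A theorem of Marcinkiewicz \cite{M} says that a measure with only
finitely many non-zero cumulants is Gaussian. The Gaussian case gives
Brauer diagrams, as in the work of Diaconis and Shahshahani \cite{DS}, and
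the remaining case gives (c).

In section~2, we recall some facts on tensor categories and study $\tC$. In
section~3, we prove Theorem~\ref{B}. Section~4 contains the proof of
Theorem~\ref{A} and the application to cyclotomic Brauer algebras.

\section{Semisimple tensor categories}

A tensor category is generated by $X$ if every object is a subquotient of a
direct sum of tensor products of copies of $X$ and $X^*$. In any tensor
category, nilpotent endomorphisms have trace $0$, and tensor products of
non-zero objects are non-zero. In a semisimple one, every simple object has
non-zero dimension, and every ind-object is a direct sum of simple objects.

Let $\Pi$ be the odd line in $\sVec$. If a tensor category contains
$\sVec$, we write $\Pi Z=\Pi\otimes Z$ and consider the super vector spaces
$$
\Hom^\bullet(Y,Z)=\Hom(Y,Z)\oplus\Hom(\Pi Y,Z).
$$
The dimension of a super vector space means its total dimension. Formulas
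in superalgebras are to be read with the Koszul sign rule. A
\textsf{polynomial superalgebra} is a free supercommutative algebra on a
possibly infinite set of even and odd generators.

The category $\Rep O_\delta$ is freely generated by an object of dimension
$\delta$ with a symmetric self-duality, and $\Rep GL_\delta$ is freely
generated by a dualizable object of dimension $\delta$
\cite[\S\S9--10]{D2}. In a product of such categories, the morphisms
between tensor products of generating objects and their duals have a basis
of Brauer diagrams. Each strand is coloured by a factor, and it is oriented
if this factor is $\Rep GL_\delta$. Both categories are semisimple if
$\delta\notin\mathbb Z$ \cite{W,D2}. They are not semisimple if
$\delta\in\mathbb Z$, since then they have a tensor functor to $\sVec$
which is not faithful.

\begin{Theorem}\cite{D1}\label{deligne}
The Schur-finite objects of a tensor category form a tensor subcategory. If
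a finitely generated tensor category consists of Schur-finite objects, then
it has an exact tensor functor to $\sVec$. This functor is unique up to
isomorphism, and it identifies the category with $\Rep(G,\epsilon)$, where
$G$ is an affine algebraic supergroup and $\epsilon\in G(F)$ acts as the
parity operator.
\end{Theorem}

In the rest of this section, $\C$ is semisimple and finitely generated. We
replace $\C$ by $\C\boxtimes\sVec$, which does not change the morphisms
between the original objects. The subcategory $\C_\fin$ of Schur-finite
objects is the union of an increasing sequence of finitely generated ones.
By uniqueness, the functors in Theorem~\ref{deligne} can be chosen
compatibly. Hence $\C_\fin$ is the category $\Rep G$ of all finite
dimensional super representations of an affine supergroup $G$, which is the
limit of a sequence of surjections of algebraic supergroups. Let
$\omega:\C_\fin\to\sVec$ be the forgetful functor. We regard $F[G]$ as a
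commutative algebra in $\Ind\C$ via left translations.

\begin{Defn}\label{deeq}
For $Z\in\C$, let $\widetilde Z=Z\otimes F[G]$. Let $\tC$ be the category
of direct summands of the $F[G]$-modules $\widetilde Z$, with the tensor
product taken over $F[G]$.
\end{Defn}

The functor $Z\mapsto\widetilde Z$ is faithful and symmetric monoidal. If
$Z\in\C_\fin$, then $\widetilde Z\cong\omega(Z)\otimes F[G]$ is a sum of
copies of $\one$ and $\Pi$ in $\tC$. We have
\begin{equation}\label{homs}
\Hom^\bullet(\widetilde Y,\widetilde Z)=\omega\bigl((Z\otimes
Y^*)_\fin\bigr).
\end{equation}
The supergroup $G$ acts on these spaces through right translations. This
action respects compositions, tensor products and traces, and the space of
invariants is $\Hom^\bullet(Y,Z)$.

\begin{Defn}
A semisimple tensor category containing $\sVec$ is \textsf{primitive} if
$\one$ and $\Pi$ are its only Schur-finite simple objects.
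\end{Defn}

\begin{Prop}\label{prim}
$\tC$ is a primitive semisimple tensor category.
\end{Prop}

\begin{proof}
The objects $(Z\otimes Y^*)_\fin$ and $(Y\otimes Z^*)_\fin$ are dual to
each other. So the pairing $(f,g)\mapsto\tr(gf)$ on morphisms of $\tC$ is
non-degenerate.

Let $Z\in\C$ be simple and let $E=\End^\bullet(\widetilde Z)$. Then
$E^G=F$. The trace does not vanish on a non-zero $G$-stable ideal of $E$.
By complete reducibility, such an ideal contains a non-zero invariant, and
so it is $E$.

Choose dual bases $\{u_i\}$, $\{u^i\}$ of $E$ for the trace form. Put
$c=\sum_iu_i\otimes u^i$, and let $h(a)=\sum_iu_iau^i$ be Higman's map. The
usual identities
$$
\sum_iau_i\otimes u^i=\sum_iu_i\otimes u^ia,\qquad
\sum_iu_ia\otimes u^i=\sum_iu_i\otimes au^i
$$
show that $h(E)$ is an ideal of the centre of $E$, and that
$c^2=\sum_jh(u_j)\otimes u^j$. Since $c$ is $G$-invariant, it defines an
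endomorphism of $Z\otimes Z$ in $\C$. Its trace is
$\sum_i\tr(u_i)\tr(u^i)=\dim Z\ne0$. Therefore $c^2\neq0$, and $h\ne0$. It
follows that $h(E)E=E$.

If $h(E)$ were a proper ideal of the centre, then $zh(E)$ would be
nilpotent for some primitive central idempotent $z$. Then $zE=zh(E)E$ would
be nilpotent, which is absurd. So $h(a)=1$ for some even $a$, and
$\sum_iu_ia\otimes u^i$ is a separability element for $E$. Hence graded
$E$-modules are semisimple, and the even part $\End(\widetilde Z)$ of $E$
is a semisimple algebra.

Consequently, each object of $\tC$ is a finite direct sum of objects $L$
with $\End(L)=F$. If $f:L\to L'$ is a non-zero morphism between two of
them, then $\tr(gf)\neq0$ for some $g$, and so $f$ is invertible. This
proves that $\tC$ is semisimple.

Finally, let $e\in E$ be the projection onto $(\widetilde Z)_\fin$. It is
an even central idempotent. It is fixed by $G(F)$, which acts on $\tC$ by
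tensor autoequivalences. It is killed by the Lie superalgebra of $G$, which
acts on $E$ by derivations. Therefore $e\in E^G=F$. If $e\ne0$, then
$\widetilde Z$ is Schur-finite. So is $Z$, and $\widetilde Z$ is a sum of
copies of $\one$ and $\Pi$.
\end{proof}

The next lemma will allow us to compare the growth in $\C$ and in $\tC$.

\begin{Lemma}\label{loss}
For $M\in\C$, we have
$$
\dim\End(M)\le\dim\End^\bullet(\widetilde M)\le
\dim\End(M)\cdot\sum_U(\dim\omega(U))^2,
$$
where $U$ ranges over the simple objects which occur in $(M\otimes
M^*)_\fin$.
\end{Lemma}

\begin{proof}
The first inequality is clear. For the second one, we may assume $M\ne0$.
The form $\langle Y,Z\rangle=\dim\Hom(Y,Z)$ on the Grothendieck ring is
positive definite, and multiplication by $U^*$ is adjoint to multiplication
by $U$. Let $j$ be a power of $2$. Repeated use of the Cauchy--Schwarz
inequality gives
$$
\left(\frac{\langle UM,M\rangle}{\langle M,M\rangle}\right)^{2j}\le
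\frac{\langle(U^*U)^jM,M\rangle}{\langle M,M\r\rangle}\le
(\dim\omega(U))^{2j}\,
\frac{\dim\End^\bullet(\widetilde M)}{\langle M,M\rangle}.
$$
Letting $j\to\infty$, we see that the multiplicity $\langle UM,M\rangle$ of
$U$ in $M\otimes M^*$ is at most $\dim\omega(U)\cdot\dim\End(M)$. Now use
\eqref{homs}.
\end{proof}

\section{Generators of certain invariant algebras}

In this section, up to the end of the proof of Theorem~\ref{key}, $\C$ is a
primitive semisimple tensor category. For $Y\in\C$, let
$$
A(Y)=\Hom^\bullet(\one,\Sym Y).
$$
We want to show that $A(Y)$ is a polynomial superalgebra.

A non-zero commutative algebra $O$ in $\Ind\C$ is \textsf{simple} if its
only ideals are $0$ and $O$. Every non-zero commutative algebra has a
simple quotient, by Zorn's lemma. Put
$$
\Gamma_O(Z)=\Hom^\bullet(\one,Z\otimes O).
$$
This is an exact functor of $Z$. The multiplication of $O$ gives products
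$\Gamma_O(Y)\otimes\Gamma_O(W)\to\Gamma_O(Y\otimes W)$. In particular, an
element $h\in\Gamma_O(Y\otimes W)$ can be contracted with
$v\in\Gamma_O(Y^*)$, which gives an element $h(v)\in\Gamma_O(W)$.

\begin{Lemma}\label{rich}
There is a simple commutative algebra $O$ in $\Ind\C$ with the following
property. For all $Y,W\in\C$ and all non-zero $h\in\Gamma_O(Y\otimes W)$,
there is an even or odd $v\in\Gamma_O(Y^*)$ with $h(v)\neq0$.
\end{Lemma}

\begin{proof}
It is enough to deal with even $h$, since $W$ can be replaced by $\Pi W$.
We first fix a simple algebra $O$ and a non-zero even
$h\in\Gamma_O(Y\otimes W)$, and we find $v$ over a larger simple algebra.

The image of the morphism $(Y\otimes W)^*\to O$ defined by $h$ generates
the unit ideal. So does each of its powers. Hence
$$
0\ne h^{\otimes N}\in\Gamma_O(Y^{\otimes N}\otimes W^{\otimes N})
\quad\text{for all }N.
$$
Let $\mathfrak S_N$ permute the factors $Y$. Since $h^{\otimes N}$ is fixed
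by simultaneous permutations of the factors $Y$ and $W$, its annihilator in
$F\mathfrak S_N$ is a proper two-sided ideal. If $N>(k-1)^2$, then every
Young diagram of size $N$ has a row or a column of length at least $k$. So
the symmetrizer and the antisymmetrizer of $\mathfrak S_k$ together
generate the unit ideal of $F\mathfrak S_N$, and they cannot both kill
$h^{\otimes k}$. If one of them kills $h^{\otimes k}$, then the same
happens for all larger $k$. Thus either no symmetrizer or no
antisymmetrizer kills the corresponding power of $h$.

Replacing $(Y,W)$ by $(\Pi Y,\Pi W)$ interchanges these two cases, so we
may assume the first one. Then $h$ is a non-nilpotent even invariant of the
algebra $\Sym Y\otimes\Sym W\otimes O$. Let $O'$ be a simple quotient of
the localization of this algebra at $h$. Then $O\subset O'$. The canonical
morphisms $Y\to O'$ and $W\to O'$ are elements $v\in\Gamma_{O'}(Y^*)$ and
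$w\in\Gamma_{O'}(W^*)$. The contraction of $h(v)$ with $w$ is the image of
$h$ in $O'$, which is a unit. So $h(v)\neq0$.

The union of a chain of simple algebras is simple, and $\Gamma_O$ commutes
with such unions. By transfinite induction, we can embed any simple algebra
in another one which contains a suitable $v$ for each $h$ defined over the
first. Starting from $\one$, we repeat this countably many times and take
the union.
\end{proof}

We fix such an algebra $O$, and write
$$
\Gamma=\Gamma_O,\qquad K=\Gamma(\one),\qquad R(Y)=\Gamma(\Sym Y).
$$
Multiplication by a non-zero even or odd element of $K$ is surjective on
$O$. So this element is invertible in $K$. Since odd elements have square
zero, $K$ is purely even, and it is a field. The multiplicity spaces of $O$
are vector spaces over $K$. Therefore
\begin{equation}\label{split}
O\cong\bigoplus_jZ_j\otimes K
\end{equation}
as a $K$-module in $\Ind\C$, where the $Z_j$ are simple, and every
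$K$-submodule of $O$ is a direct summand.

The algebra $R(Y)$ is graded and supercommutative, with $R(Y)_0=K$. Its
homogeneous elements are always assumed to be even or odd. We call a family
of homogeneous elements of $R(Y)_+$ \textsf{free} if it is linearly
independent over $K$ modulo $R(Y)_+^2$. The proof of part (a) below is that
of Erman, Sam and Snowden \cite[\S2]{ESS}. We include it because we need
odd generators.

\begin{Prop}\label{big} Let $Y,Z\in\C$.
\begin{itemize}
\item[(a)] $R(Y)$ is the polynomial superalgebra over $K$ on any maximal
free family.
\item[(b)] $\Gamma(\Sym Y\otimes Z)$ is a free $R(Y)$-module.
\end{itemize}
\end{Prop}

\begin{proof}
Write $R=R(Y)$. Each even or odd $v\in\Gamma(Y^*)$ defines a $K$-linear
derivation $\partial_v$ of $R$ of degree $-1$. The differential
$\Sym^nY\to Y\otimes\Sym^{n-1}Y$ is injective for $n>0$. By
Lemma~\ref{rich}, an element killed by all $\partial_v$ lies in $K$.

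A maximal free family $\mathcal E$ generates $R$. Suppose by induction that
the polynomial superalgebra $K[\mathcal E_{<d}]$ embeds in $R$. Its image
contains all elements of degree less than $d$. So each $\partial_v$ lifts
to a derivation of $K[\mathcal E_{\le d}]$ which maps $\mathcal E_{\le d}$
into $K[\mathcal E_{<d}]$.

Suppose that $\Phi$ is a non-zero homogeneous element of least degree in
the kernel of $K[\mathcal E_{\le d}]\to R$. Then $\partial_v\Phi=0$ for all
$v$. Write $\Phi=\Phi_k+\Phi_{k-1}+\cdots$, where $\Phi_i$ has degree $i$
in the variables $\mathcal E_d$, $\Phi_k\ne0$ and $k\ge1$. The terms of
degree $k$ in $\partial_v\Phi$ show that the coefficients of $\Phi_k$ lie
in $K$. Choose a monomial $\nu$ in $\mathcal E_d$ which occurs in
$\partial\Phi_k/\partial x$ for some $x\in\mathcal E_d$. Let $c_x\in K$ and
$a\in K[\mathcal E_{<d}]$ be its coefficients in
$\partial\Phi_k/\partial x$ and in $\Phi_{k-1}$. The coefficient of $\nu$
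in $\partial_v\Phi$ is $\partial_v(\sum_xc_xx+a)$. Hence $\sum_xc_xx+a=0$
in $R$. Since $a\in R_+^2$, this contradicts the freeness of $\mathcal E$.
This proves (a).

For (b), apply (a) to $Y\oplus Z$, with a maximal free family which is
homogeneous in both $Y$ and $Z$. The part of degree one in $Z$ is the free
$R(Y)$-module on the generators of degree one in $Z$.
\end{proof}

We also need a fact from commutative algebra.

\begin{Lemma}\label{depth}
Let $T$ be a supercommutative $K$-algebra which is flat over a polynomial
superalgebra $S=K[x_1,\dots,x_r]$. Let $\Delta_1,\dots,\Delta_{r+1}$ be a
regular sequence of even elements of $T$, and let $N$ be a finitely
generated $S$-module. If an element of $T\otimes_SN$ is killed by a power
of each $\Delta_l$, then it is zero.
\end{Lemma}

\begin{proof}
Say that a $T$-module $M$ has depth at least $j$ if
$\Ext^i_{K[\Delta_1,\dots,\Delta_{r+1}]}(K,M)=0$ for $i<j$. Then $T$ has
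depth at least $r+1$. It is enough to show that $T\otimes_SN$ has depth at
least $1$.

Write $S=S_0\otimes\Lambda$, where $S_0$ is an ordinary polynomial ring and
$\Lambda$ is an exterior algebra. Since $\Lambda$ is local and
self-injective, there is an exact sequence
$0\to S_0\to Q^0\to Q^1\to\cdots$ in which the $Q^i$ are free $S$-modules
of finite rank. Hence $T\otimes_SS_0$ has depth at least $r+1$. A finitely
generated $S_0$-module $N$ has a resolution of length at most $r$ by
finitely generated projective $S_0$-modules. So $T\otimes_SN$ has depth at
least $1$ in this case. A general $N$ has a finite filtration with such
quotients.
\end{proof}

The following theorem is the key to the paper.

\begin{Theorem}\label{key}
For every $Y\in\C$, the algebra $A(Y)$ is the polynomial superalgebra over
$F$ on any minimal set of homogeneous generators.
\end{Theorem}

\begin{proof}
We have $A(Y)\otimes K\subset R(Y)$. By Proposition~\ref{big}, it is enough
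to show that the given generators form a free family in $R(Y)$. Suppose
not, and let $n$ be the least degree in which this fails. Let $y$ be the
finite list of the generators of degree less than $n$. There is a
non-trivial $K$-linear combination $f$ of generators of degree $n$ and of
the same parity, such that $f\in R(Y)_+^2$.

\smallskip
\emph{Step 1. The partial derivatives of $f$.} Extend $y$ to a maximal free
family. Then $f=\Phi(x,y)$, where $\Phi$ is a polynomial over $K$ and
$x=(x_1,\dots,x_r)$ consists of further members of this family, all of
degree less than $n$.

We claim that $\Phi(x,0)\neq0$. Otherwise, $f$ lies in the ideal of $R(Y)$
generated by $y$. A $K$-linear retraction $O\to\one\otimes K$ induces an
$A(Y)\otimes K$-linear retraction $R(Y)\to A(Y)\otimes K$. So $f$ lies in
the ideal of $A(Y)\otimes K$ generated by $y$. This contradicts the
minimality of the set of generators.

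Put $g_i=\partial\Phi(x,0)/\partial x_i\in K[x]$. These elements are not
all zero, and the degrees of the non-zero ones lie strictly between $0$ and
$n$.

\smallskip
\emph{Step 2. Polarization.} For $1\le l\le r+1$ and $1\le j\le r$, let
$Y_{lj}$ be a copy of $Y$ if $x_j$ is even, and a copy of $\Pi Y$ if $x_j$
is odd. Put $Y'=Y\oplus\bigoplus_{l,j}Y_{lj}$. The identification of $Y$
with $Y_{lj}$ induces a $K$-linear derivation $D_{lj}:R(Y)\to R(Y')$ of the
same parity as $x_j$. It maps $A(Y)$ into $A(Y')$.

We claim that the lists $x$, $y$, $D_{lj}x$, $D_{lj}y$, for all $l$ and
$j$, together form a free family in $R(Y')$. By the multigrading, we can
treat each pair $(l,j)$ separately. Consider the part of $R(Y')$ which has
degree one in $Y_{lj}$ and degree zero in the other new summands. Up to
parity, it is $\Gamma(\Sym Y\otimes Y)$, and it meets $R(Y')_+^2$ in
$R(Y)_+\Gamma(\Sym Y\otimes Y)$. The multiplication
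$\Sym Y\otimes Y\to\Sym Y$ maps this intersection into $R(Y)_+^2$. By
Euler's formula, it maps $D_{lj}z$ to $\pm(\deg z)z$ for homogeneous
$z\in R(Y)$. Since $(x,y)$ is free, the claim follows.

Let $\overline R$ be the quotient of $R(Y')$ by the ideal generated by $y$
and all $D_{lj}y$. It is a polynomial superalgebra which has the $x_i$ and
the $D_{lj}x_i$ among its variables. By the chain rule,
\begin{equation}\label{chain}
D_{lj}f=\sum_{i=1}^r(D_{lj}x_i)\,g_i\quad\text{in }\overline R.
\end{equation}
Fix $l$. If we replace the odd entries of the matrix $(D_{lj}x_i)_{j,i}$ by
zero, we get a block diagonal matrix whose blocks have distinct even
variables as entries. Let $\Delta_l$ be its determinant. The odd entries
generate a nilpotent ideal, so $(D_{lj}x_i)_{j,i}$ is invertible over
$\overline R[\Delta_l^{-1}]$. The elements $\Delta_1,\dots,\Delta_{r+1}$
are non-constant polynomials in disjoint sets of even variables. Hence they
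form a regular sequence in $\overline R$.

\smallskip
\emph{Step 3. The ideal generated by the $g_i$ descends.} Consider the
supercommutative $K$-algebra
$$
T'=\Hom^\bullet\bigl(\one,\Sym Y'\otimes(O\otimes_KO)\bigr).
$$
The two factors $O$ give two homomorphisms $R(Y')\to T'$, which we denote
by $z\mapsto z^{(1)}$ and $z\mapsto z^{(2)}$. By \eqref{split} and
Proposition~\ref{big}(b), $T'$ is a free $R(Y')$-module via either of them.
They agree on $A(Y')\otimes K$. In particular, they agree on $y$, $D_{lj}y$
and $D_{lj}f$.

Let $T$ be the quotient of $T'$ by the ideal generated by $y$ and all
$D_{lj}y$. Then $T$ is a free $\overline R$-module via either homomorphism.
So $T$ is flat over $S=K[x^{(2)}]$, and
$\Delta_1^{(1)},\dots,\Delta_{r+1}^{(1)}$ is a regular sequence in $T$. Put
$$
M=T\big/\textstyle\sum_ig_i^{(2)}T.
$$
Applying both homomorphisms to \eqref{chain}, we obtain
$$
\sum_i(D_{lj}x_i)^{(1)}g_i^{(1)}=\sum_i(D_{lj}x_i)^{(2)}g_i^{(2)}=0
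\quad\text{in }M.
$$
By Step~2, the image of $g_i^{(1)}$ in $M$ vanishes after inverting any one
of the $\Delta_l^{(1)}$. Lemma~\ref{depth} shows that this image is zero.
In other words,
\begin{equation}\label{descent}
g_i^{(1)}\in\sum_{j=1}^rg_j^{(2)}T\quad\text{for all }i.
\end{equation}

\smallskip
\emph{Step 4. A Schur-finite object.} Let $B$ be the quotient of $\Sym Y$
by the ideal generated by $y$. Choose a non-zero $g_i$ of least degree, say
$e$. Since $0<e<n$, the space $A(Y)_e$ lies in the ideal generated by $y$.
So $B_e$ has no summand $\one$ or $\Pi$.

The image of $g_i$ in $\Gamma(B)=R(Y)/(y)$ is non-zero. Choose a projection
of $B_e$ onto a simple object $Z$ such that the image of $g_i$ in
$\Gamma(Z)$ is still non-zero. For each $g_j$ of degree $e$, let
$u_j\in\Gamma(Z)$ be its image. We take the part of \eqref{descent} which
has degree $e$ in $Y$ and degree zero in all $Y_{lj}$, and project it to
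$Z$. This gives
\begin{equation}\label{finite}
u_i^{(1)}=\sum_{\deg g_j=e}u_j^{(2)}c_j,\qquad
c_j\in\Hom^\bullet(\one,O\otimes_KO).
\end{equation}

After changing the parity of $Z$ if necessary, we may assume that $u_i$ is
even. It corresponds to a non-zero $K$-linear morphism $Z^*\otimes K\to O$.
This morphism is injective, since $Z^*\otimes K$ is a simple $K$-module in
$\Ind\C$. So it has a $K$-linear retraction. Applying this retraction to
the first factor $O$ in \eqref{finite}, we get
$$
\mathrm{coev}_Z=\sum_ju_j\otimes c_j'\quad\text{in }\Gamma(Z\otimes Z^*),
\qquad c_j'\in\Gamma(Z^*).
$$
Thus the identity of the $O$-module $Z\otimes O$ factors through
$U\otimes O$ for some finite dimensional super vector space $U$. Choose a
Schur functor $\mathbb S_\lambda$ which kills $U$. Then
$\mathbb S_\lambda(Z)\otimes O=0$, and so $Z$ is Schur-finite. Since $\C$
is primitive, $Z$ is $\one$ or $\Pi$. This is a contradiction.
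\end{proof}

We now drop the assumption that $\C$ is primitive.

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $\C$ is generated by $Y$. Put $A=(\Sym Y)_\fin$. Let $P$
be a graded complement of $A_+^2$ in $A_+$, and let $H$ be a graded
complement of the ideal generated by $A_+$ in $\Sym Y$. By \eqref{homs}, a
homogeneous basis of $\omega(P)$ is a minimal set of generators of
$\omega(A)=A(\widetilde Y)$. Proposition~\ref{prim} and Theorem~\ref{key}
give $\Sym P\cong A$.

Let $Z\in\tC$ be simple. We apply Theorem~\ref{key} to
$\widetilde Y\oplus Z^*$ and take the part of degree one in $Z^*$. This
shows that $\Hom^\bullet(Z,\Sym\widetilde Y)$ is a graded free
$A(\widetilde Y)$-module. It is therefore freely generated by
$\Hom^\bullet(Z,\widetilde H)$. So the multiplication
$A\otimes H\to\Sym Y$ becomes an isomorphism in $\tC$. Hence it is an
isomorphism in $\C$.
\end{proof}

Let $X_1,\dots,X_n\in\C$. For a non-empty subset $I\subset\{1,\dots,n\}$,
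put $X_I=\bigotimes_{i\in I}X_i$. Let $P_I$ be a complement in $(X_I)_\fin$
of the sum of the subobjects $(X_{I'})_\fin\otimes(X_{I''})_\fin$, where
$I=I'\sqcup I''$ and $I',I''\neq\emptyset$. Up to isomorphism, $P_I$
depends only on the objects $X_i$, $i\in I$. It is additive in each of
them, and it commutes with changes of parity.

\begin{Cor}\label{multi}
We have
$$
(X_1\otimes\cdots\otimes X_n)_\fin=\bigoplus_\pi\ \bigotimes_{I\in\pi}P_I,
$$
where $\pi$ ranges over the set partitions of $\{1,\dots,n\}$.
\end{Cor}

\begin{proof}
Apply the above proof to $Y=X_1\oplus\cdots\oplus X_n$, with a multigraded
complement $P$ which contains all $P_I$. Then take the part of multidegree
$(1,\dots,1)$.
\end{proof}

\section{Proof of Theorem~\ref{A}}

In this section, $\C$ is a semisimple tensor category generated by
$X\ne0$, and $d_n=\dim\End(X^{\otimes n})$. Put $Y=X\oplus X^*$. Let $P_n$
be the object $P_{\{1,\dots,n\}}$ for $X_1=\cdots=X_n=Y$, and define
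$$
a_n=\dim\Hom^\bullet(\one,\widetilde Y^{\otimes n}),\qquad
p_n=\dim\omega(P_n).
$$
By \eqref{homs} and Corollary~\ref{multi},
\begin{equation}\label{exp}
\sum_{n\ge0}a_n\frac{z^n}{n!}=\exp p(z),\qquad\text{where }
p(z)=\sum_{n\ge1}p_n\frac{z^n}{n!}.
\end{equation}

The second half of the next proof is an easy case of Marcinkiewicz's
theorem \cite{M}.

\begin{Prop}\label{gauss}
Either $p_n=0$ for all $n\ge3$, or $p_n\neq0$ for infinitely many $n$.
\end{Prop}

\begin{proof}
For a simple object $L$ of $\tC$, let $m_L(i)$ be the total multiplicity of
$L$ and $\Pi L$ in $\widetilde Y^{\otimes i}$. Note that $L\not\cong\Pi L$,
because $\dim L\neq0$. Since $\tC$ is semisimple and $\widetilde Y$ is
self-dual, $a_{i+j}=\sum_Lm_L(i)m_L(j)$, where $L$ ranges over the simple
objects up to parity. So the matrix $(a_{i+j})$ is positive semidefinite.
By Hamburger's theorem, the $a_n$ are the moments of a probability measure
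$\mu$ on $\mathbb R$.

Suppose that $p(z)$ is a polynomial of degree $d\ge3$. Then the series
\eqref{exp} converges everywhere, and $\exp p(z)=\int e^{zx}\,d\mu(x)$ for
all $z\in\mathbb C$. Taking absolute values gives
$\operatorname{Re}p(z)\le p(\operatorname{Re}z)$. Put
$z=\rho\exp(2\pi\sqrt{-1}/d)$ and let $\rho\to\infty$. Since $p_d>0$, we
get $1\le\cos^d(2\pi/d)$. This is false for $d\ge3$.
\end{proof}

\begin{Prop}\label{caseb}
Suppose that $p_n=0$ for all $n\ge3$, and that $X$ is not Schur-finite.
Then Theorem~\ref{A}(b) holds.
\end{Prop}

\begin{proof}
A simple object $L$ of $\tC$ cannot satisfy $L^*\cong\Pi L$, because
$\dim L\ne0$. If $L$ has a skew-symmetric self-duality, then $\Pi L$ has a
symmetric one. Hence, up to parity, the simple summands of $\widetilde Y$
other than $\one$ can be listed without repetition as
\begin{equation}\label{list}
V_1,\dots,V_a,\quad V_{a+1},V_{a+1}^*,\dots,V_s,V_s^*,
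\end{equation}
where $V_1,\dots,V_a$ have symmetric self-dualities. We have $s\ge1$, since
$X$ is not Schur-finite. Put $\gamma_i=\dim V_i$. The universal properties
give a symmetric monoidal functor to $\tC$ from the product category in
Theorem~\ref{A}(b).

Apply Corollary~\ref{multi} in $\tC$ to objects $X_1,\dots,X_n$ from
\eqref{list}. We have $P_I=0$ if $|I|=1$. By assumption, the same is true
if $|I|\ge3$. If $I=\{i,j\}$, then $P_I$ is $\one$ when $X_j\cong X_i^*$,
and it is zero otherwise. Therefore, the coloured Brauer diagrams form a
basis of $\Hom^\bullet(\one,X_1\otimes\cdots\otimes X_n)$. By rigidity, our
functor is fully faithful. Since $\widetilde Y$ and $\Pi$ generate $\tC$,
it is an equivalence. As $\tC$ is semisimple, no $\gamma_i$ is an integer.

It remains to compute the limit. By Corollary~\ref{multi}, every simple
object $U$ in $(X^{\otimes n}\otimes X^{*\otimes n})_\fin$ occurs in
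$(P_1\oplus P_2)^{\otimes j}$ for some $j\le2n$. So the matrix coefficients
of $U$ are polynomials of degree at most $2n$ in a fixed finite subset of
$F[G]$. The matrix coefficients of the simple representations, taken up to
parity, are linearly independent. Hence $\sum_U(\dim\omega(U))^2$ is
bounded by a polynomial in $n$. By Lemma~\ref{loss}, we may replace $d_n$
by $\widetilde d_n=\dim\End^\bullet(\widetilde X^{\otimes n})$.

Counting both parities, let $c$, $u_i$ $(1\le i\le s)$ and $v_i$
$(a<i\le s)$ be the multiplicities of $\one$, $V_i$ and $V_i^*$ in
$\widetilde X$. Let $\zeta_1,\dots,\zeta_s$ be independent standard
Gaussian variables, real for $i\le a$ and complex for $i>a$. By Wick's
formula, their joint moments count coloured Brauer diagrams. So
$\widetilde d_n=\mathbb E|\chi|^{2n}$, where
$$
\chi=c+\sum_{i\le s}u_i\zeta_i+\sum_{i>a}v_i\overline{\zeta_i}.
$$
The real and imaginary parts of $\chi$ are independent Gaussian variables.
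The variance of the real part is $\kappa/2$, where
$$
\kappa=2\sum_{i\le a}u_i^2+\sum_{i>a}(u_i+v_i)^2,
$$
and that of the imaginary part is at most $\kappa/2$. Therefore,
$\widetilde d_n\ge(2n-1)!!\,(\kappa/2)^n$. On the other hand,
$\sum_n\widetilde d_nz^n/n!=\mathbb E\exp(z|\chi|^2)$ is finite for
$0<z<1/\kappa$. It follows that $(\widetilde d_n/n!)^{1/n}$ converges to
the positive integer $\kappa$.
\end{proof}

\begin{Prop}\label{casec}
Suppose that $p_k\neq0$ for infinitely many $k$. Then Theorem~\ref{A}(c)
holds.
\end{Prop}

\begin{proof}
Suppose $p_k\neq0$. By additivity, there are $i,j\ge0$ with $i+j=k$ such
that the object $P=P_I$ attached to $i$ copies of $X$ and $j$ copies of
$X^*$ is non-zero. Let $N\ge1$ and $n=kN$. We apply Corollary~\ref{multi}
to $M=X^{\otimes iN}\otimes X^{*\otimes jN}$, and keep the set partitions
in which each block contains $i$ factors $X$ and $j$ factors $X^*$. This
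shows that $M$ contains the direct sum of
$$
q=\frac{(iN)!\,(jN)!}{(i!\,j!)^N\,N!}\ \ge\ \frac{N^{n-N}}{(e^2k)^N}
$$
copies of $P^{\otimes N}$. Here we have used the bounds
$(l/e)^l\le l!\le e\sqrt l\,(l/e)^l$ for $l\ge1$. By rigidity and symmetry,
$\dim\End(M)=d_n$. Hence $d_n\ge q^2$, and
\begin{equation}\label{lower}
d_n^{1/n}\ge N^{2-2/k}(e^2k)^{-2/k}\qquad(n=kN).
\end{equation}

The sequence $d_n$ is non-decreasing. For fixed $k$, \eqref{lower}
therefore gives $\log d_n\ge(2-2/k)\,n\log n-O(n)$ for all $n$. Since $k$
can be arbitrarily large, the first assertion follows.

For the second one, take $N=\lceil e^k\rceil$ and let $k\to\infty$ with
$p_k\ne0$. Then $N\sim n/\log n$, and the right hand side of \eqref{lower}
is asymptotic to $(n/(e\log n))^2$. It is well known that
$b_n^{1/n}\sim n/(e\log n)$ \cite[Chapter~6]{dB}. Hence
$b_{2n}^{1/n}\sim4\,(n/(e\log n))^2$, and the result follows.
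\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
If $X$ is Schur-finite, then $d_n\le(\dim\omega(X))^{2n}$, and (a) holds.
Otherwise, (b) or (c) holds by Propositions~\ref{gauss}, \ref{caseb} and
\ref{casec}. The three growth rates exclude each other.
\end{proof}

We return to the cyclotomic Brauer algebras. Suppose that $X$ has a
non-degenerate symmetric form and an isometry $t$ with $t^m=1$. Put
$\delta_j=\tr(t^j)$. Then $\delta_j=\delta_{m-j}$. The symmetries, the
contractions of adjacent factors and the actions of $t$ on the factors
satisfy the defining relations of $\cba{n}$ in \cite[\S2]{RX}. So there are
homomorphisms
$$
\phi_n:\cba{n}\longrightarrow\End(X^{\otimes n}).
$$
Let $\xi$ be a primitive $m$-th root of unity, and put
$\bar\delta_i=\sum_{j=1}^m\delta_j\xi^{ij}$. By \cite{W,R,RX}, $\cba{n}$ is
semisimple for all $n$ if and only if $\bar\delta_i\notin m\mathbb Z$ for
all $i$.

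\begin{Cor}\label{cyc}
Keep this notation. Suppose that $\one$ is the only Schur-finite simple
object of $\C$, that $\Hom(\one,X)=0$, and that $1,t,\dots,t^{m-1}$ is a
basis of $\End(X)$.
\begin{itemize}
\item[(a)] Every $\phi_n$ is injective.
\item[(b)] If there is an $\varepsilon>0$ such that
$d_n\le(n!)^{2-\varepsilon}$ for infinitely many $n$, then every $\phi_n$
is an isomorphism.
\item[(c)] The parameters which occur in (b) are exactly those with
$\delta_j=\delta_{m-j}$ and $\bar\delta_i\notin m\mathbb Z$ for all $i,j$.
\end{itemize}
\end{Cor}

\begin{proof}
We identify $\End(X^{\otimes n})$ with $\Hom(\one,X^{\otimes2n})$ by means
of the form. A labelled Brauer diagram then becomes a product of $n$
elements of the given basis of $\Hom(\one,X\otimes X)$, placed according to
a matching. Since $X_\fin=0$, Corollary~\ref{multi} shows that these
products are linearly independent. This proves (a).

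Under the assumption in (b), Propositions~\ref{gauss} and \ref{casec} give
$p_k=0$ for $k\ge3$. By Corollary~\ref{multi}, the same products then span
$\Hom(\one,X^{\otimes2n})$. This proves (b).

In the situation of (b), all $\cba{n}$ are semisimple. So the conditions in
(c) are necessary. Conversely, suppose that they hold. Take one factor
$\Rep O_{\bar\delta_i/m}$ for each $i\in\mathbb Z/m\mathbb Z$ with $i=-i$,
and one factor $\Rep GL_{\bar\delta_i/m}$ for each of the remaining pairs
$\{i,-i\}$. The product of these factors is semisimple. Its Schur functors
decompose as they do for classical groups of large rank, where the
dimension of a fixed non-trivial tensor representation is unbounded. So
$\one$ is its only Schur-finite simple object. Label the generating objects
and their duals as $X_i$, with $X_i^*=X_{-i}$. Then $X=\bigoplus_iX_i$,
with $t$ acting on $X_i$ by $\xi^i$, has the required properties.
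\end{proof}

\begin{Remark}
We have used semisimplicity throughout. However, the quotient of any tensor
category by its negligible morphisms is semisimple \cite{AK}. So the three
growth alternatives in Theorem~\ref{A} hold in every tensor category,
provided that $d_n$ is taken to be the rank of the trace form on
$\End(X^{\otimes n})$. We make no claim about the full centralizer algebras
in the non-semisimple case, or about fields of positive characteristic.
\end{Remark}

\end{document}
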